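\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ep}{\mathrm e}

\title[Large prime factors of consecutive integers]{A power-of-logarithm improvement in the Sylvester--Schur problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For large $k$ and every $n\ge k^{3/2}$, we prove that one of $n+1,\ldots,n+k$ has a prime factor $\gg k(\log k)^{3/2}(\log\log k)^{-1/2}$. The best previous uniform bound, from 1974, was $k\log k\,\log\log k/\log\log\log k$. We obtain the corresponding improvements for runs of consecutive smooth numbers and for prime factors of binomial coefficients. The proof combines estimates for reciprocal phases with an auxiliary rational function, which replaces linear forms in logarithms and shows that few primes near $k$ divide a term to a high power. The bound $k^{1+c}$ conjectured by Erd\H os remains open.
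\end{abstract}
\maketitle

\section{Introduction and statements}

Call $n+1,\ldots,n+k$ the \emph{terms} of a block of consecutive integers. Let $P(n,k)$ be the greatest prime factor of their product, and let $S(n,k;y)$ be the number of terms with no prime factor exceeding $y$. Put
\begin{equation}\label{eq:notation}
 L=\log k,\qquad L_2=\log\log k,\qquad u=\frac{\log n}{\log k}.
\end{equation}
All implied constants are absolute, and $o(1)$ refers to $k\to\infty$, \emph{uniformly} in $n$ and $y$.

\begin{theorem}[Uniform bound]\label{thm:main}
There is an absolute constant $c>0$ such that, for all sufficiently large $k$ and all $n\ge k^{3/2}$,
\begin{equation}\label{eq:main}
 P(n,k)>c\,k\,\frac{(\log k)^{3/2}}{(\log\log k)^{1/2}}.
\end{equation}
More precisely, for $k\le y\le kL^2$,
\begin{equation}\label{eq:count}
 S(n,k;y)\le\frac ku+O\left(\frac{kL_2}{L}+\frac{yL_2^{1/2}}{L^{3/2}}\right).
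\end{equation}
\end{theorem}

For larger $n$ the proof gives more.

\begin{theorem}[Dependence on the position]\label{thm:position}
Fix $\varepsilon>0$. For $k\ge k_0(\varepsilon)$ and all $n\ge k^{3/2}$,
\begin{equation}\label{eq:position}
 P(n,k)\ge k\min\left\{\Bigl(\frac12-\varepsilon\Bigr)\log n,\ \frac{(\log k)^2}{250\log\log k}\right\}.
\end{equation}
\end{theorem}

Following Erd\H os \cite{Er55}, let $f(y)$ be the least $k$ such that any $k$ consecutive integers greater than $y$ include one with a prime factor greater than $y$.

\begin{corollary}\label{cor:runs}
For all sufficiently large $y$,
\begin{equation}\label{eq:runs}
 f(y)\ll y\,\frac{(\log\log y)^{1/2}}{(\log y)^{3/2}}.
\end{equation}
\end{corollary}

The theorem of Sylvester \cite{Sy} and Schur states that $P(n,k)>k$ for $n\ge k$. Erd\H os \cite{Er55} proved $f(y)\ll y/\log y$. Work of Ramachandra and Shorey \cite{RS}, Jutila \cite{Ju} and Shorey \cite{Sh}, using exponential sums and linear forms in logarithms, led in 1974 to
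\begin{equation}\label{eq:old}
 P(n,k)\gg kL\,\frac{L_2}{\log L_2}\quad(n\ge k^{3/2}),\qquad
 f(y)\ll\frac{y\log\log\log y}{\log y\,\log\log y}.
\end{equation}
These are the best uniform bounds recorded in \cite{BB} and \cite[\S3.2]{ST}, and we know of no later improvement. The two questions are Problems 683 and 961 in \cite{Bl}. Theorem~\ref{thm:main} and Corollary~\ref{cor:runs} improve \eqref{eq:old} by the factor $(\log k)^{1/2-o(1)}$, respectively $(\log y)^{1/2-o(1)}$.

Several bounds depending on $n$ are listed in \cite[\S3.2]{ST}. Sander's bound $P(n,k)\gg k^{1+c'/u^2}$ applies for $2<u\ll(L/L_2)^{1/2}$. Beyond this range the list consists of \eqref{eq:old}, Ramachandra's bound $kL(\log\log n/L_2)^{1/2}$, and the bound $k\log\log n$ of Shorey and Tijdeman. Theorem~\ref{thm:position} is stronger than all three as long as $\log\log n=o(L^2/L_2)$. Shorey and Tijdeman also proved $P(n,k)\ge(\frac12-\varepsilon)k\log n$ under the $abc$ conjecture \cite[Theorem~8.2]{ST}. Theorem~\ref{thm:position} makes this unconditional for $\log n\le L^2/(125L_2)$.

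A block of smooth numbers must draw its logarithmic mass $k\log n$ from primes a little larger than $k$. Either many such primes divide the block, or they divide it to high powers. The first possibility is treated by exponential sums, as in \cite{Ju}. The main new step, Proposition~\ref{prop:powers}, treats the second, with no restriction on the size of the exponent. For a fixed exponent $b$, the use of polynomial identities to separate the integers $q$ for which $q^b$ divides a term goes back to Halberstam and Roth \cite{HR}; see also Filaseta and Trifonov \cite{FT}. Our use of small integer relations of growing order follows Konyagin's treatment of $b=1$ \cite{Ko}, which was recently applied in \cite{DT}. To allow arbitrarily large $b$ we use poles of high order, and we secure nonvanishing by differentiation, in the manner of Thue.

\section{A derivative estimate for reciprocal phases}\label{sec:derivative}

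Write $\ep(t)=\exp(2\pi it)$, and let $\|t\|$ be the distance from $t$ to the nearest integer. We quote two classical estimates. Let $X\ge2$, and let $\phi$ be real and smooth on $[X,2X]$ with
\begin{equation}\label{eq:derivatives}
 \frac F2\le\frac{t^j}{j!}\,|\phi^{(j)}(t)|\le2F\qquad(j\ge1,\ X\le t\le2X).
\end{equation}
Van der Corput's sixth derivative test \cite[Theorem~2.9]{GK} gives
\begin{equation}\label{eq:vdc}
 \sum_{X<m\le2X}\ep(\phi(m))\ll F^{1/62}X^{56/62}+\frac XF.
\end{equation}
If $F\ge X^4$ and $(\log F)^2\le10^{-3}(\log X)^3$, Vinogradov's estimate \cite[Theorem~8.25]{IK}, in the form \cite[Lemma~4.1]{MRSTT} with $\alpha=2$, gives
\begin{equation}\label{eq:vinogradov}
 \sum_{X<m\le2X}\ep(\phi(m))\ll X\exp\left(-2^{-18}\frac{(\log X)^3}{(\log F)^2}\right).
\end{equation}

\begin{lemma}[Reciprocal form]\label{lem:reciprocal}
There is an absolute constant $c_0>0$ such that, if $X\ge2$, $F\ge X^{1/4}$ and $(\log F)^2\le10^{-3}(\log X)^3$, then
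\[
 \sum_{X<m\le2X}\ep\left(\frac{FX}m\right)\ll X\exp\left(-c_0\frac{(\log X)^3}{(\log F)^2}\right).
\]
\end{lemma}
\begin{proof}
For $\phi(t)=FX/t$ the middle expression in \eqref{eq:derivatives} equals $FX/t$, so \eqref{eq:derivatives} holds. If $F\ge X^4$, apply \eqref{eq:vinogradov}. Otherwise \eqref{eq:vdc} bounds the sum by $O(X^{30/31})$. This suffices, since $(\log X)^3/(\log F)^2\le16\log X$.
\end{proof}

\section{Prime divisors just above the block length}\label{sec:primes}

Let $\mathcal P(y)$ be the set of primes in $(k,y]$ that divide a term, and put
\begin{equation}\label{eq:mass}
 \Theta(y)=\sum_{p\in\mathcal P(y)}\log p.
\end{equation}
The prime number theorem gives $\Theta(y)\le(1+o(1))y$ for $y\ge k$. In the range of Vinogradov's estimate there is a much better bound. The argument is standard, and we include it to obtain the precise form needed.

\begin{proposition}[Mass of distinct primes]\label{prop:primes}
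There is an absolute constant $c_1>0$ such that, for large $k$ and $3/2\le u\le c_1(L/L_2)^{1/2}$,
\begin{equation}\label{eq:prime-bound}
 \Theta(kL^2)\ll kL_2.
\end{equation}
\end{proposition}
\begin{proof}
Let $Q=2^ik\le kL^2$ with $i\ge0$ an integer, and let $N(Q)$ count the primes in $(Q,2Q]$ that divide a term. There are $O(L_2)$ values of $Q$, and $\log(2Q)\ll L$. It therefore suffices to prove $N(Q)\ll k/L$.

Put $J=\lceil Q/(2k)\rceil$, so that $Q/(2k)\le J\le Q/k$. Every prime counted by $N(Q)$ satisfies
\[
 \|n/p\|\le\min\{k/Q,1/2\}=1/(2J).
\]
The normalized Fej\'er kernel
\[
 \Phi(t)=\frac1J\sum_{|j|<J}\Bigl(1-\frac{|j|}J\Bigr)\ep(jt)
\]
is nonnegative, and is at least $4/\pi^2$ for $\|t\|\le1/(2J)$. Put $z=k^{1/20}$. Selberg's sieve (see \cite[Chapter~6]{IK}) supplies real weights $\lambda_d$, supported on $d\le z$, with
\[
 \lambda_1=1,\qquad|\lambda_d|\le1,\qquad
 \sum_{d_1,d_2}\frac{\lambda_{d_1}\lambda_{d_2}}{[d_1,d_2]}\le\frac1{\log z}.
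\]
Since $Q>z$, we have
\begin{equation}\label{eq:sieve}
 N(Q)\ll\sum_{Q<m\le2Q}\Bigl(\sum_{d\mid m}\lambda_d\Bigr)^2\Phi\left(\frac nm\right).
\end{equation}
The frequency $j=0$ contributes at most $J^{-1}(Q/\log z+O(z^2))\ll k/L$.

For $0<|j|<J$, expand the square and write $g=[d_1,d_2]\le k^{1/10}$. Up to complex conjugation, the sum over multiples of $g$ is the sum in Lemma~\ref{lem:reciprocal} with
\[
 X=Q/g,\qquad F=|j|n/Q.
\]
Here $k^{9/10}\le X\le kL^2$ and $k^{1/2}L^{-2}\le F\le n$. Thus, for large $k$, we have $F\ge X^{1/4}$ and
\[
 \frac{(\log X)^3}{(\log F)^2}\ge\frac L{2u^2}\ge\frac{L_2}{2c_1^2}\ge10^3.
\]
Choose $c_1$ so that $c_0/(2c_1^2)\ge6$. The lemma then bounds each such sum by $O(Q/(gL^6))$. The Fourier coefficients of $\Phi$ sum to $1$, and $\sum_{d_1,d_2\le z}[d_1,d_2]^{-1}\ll L^3$. Hence the nonzero frequencies contribute $O(Q/L^3)=O(k/L)$ to \eqref{eq:sieve}.
\end{proof}

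\section{The auxiliary rational function}\label{sec:auxiliary}

We use Siegel's lemma in the following form \cite[Lemma~2.9.1]{BG}. A system of $m$ homogeneous linear equations in $D>m$ unknowns, with integer coefficients of absolute value at most $C\ge1$, has a nonzero integer solution with entries of absolute value at most $(DC)^{m/(D-m)}$.

\begin{lemma}[Exact order at infinity]\label{lem:auxiliary}
Let $r,d,M,H$ be positive integers with $D=rd\ge2M$, and let $h_1,\ldots,h_r$ be distinct integers in $[0,H)$. There are integers $c_{j,l}$ with $\sum_{j,l}|c_{j,l}|\le D^2H^D$ such that, for $|X|>H$,
\begin{equation}\label{eq:G}
 G(X):=\sum_{j=1}^r\sum_{l=1}^d\frac{c_{j,l}}{(X+h_j)^l}
 =\sum_{s\ge M}g_sX^{-s},\qquad g_M\ne0.
\end{equation}
The $g_s$ are integers, and $|g_s|\le D^2H^{D+s}$.
\end{lemma}
\begin{proof}
For an integer $h\in[0,H)$ we have
\begin{equation}\label{eq:laurent}
 (X+h)^{-l}=\sum_{s\ge l}\binom{s-1}{l-1}(-h)^{s-l}X^{-s}.
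\end{equation}
The coefficient of $X^{-s}$ is an integer of absolute value at most $(1+h)^{s-1}\le H^s$.

Consider $R(X)=\sum_{j\le r}\sum_{l\le d}\beta_{j,l}(X+h_j)^{-l}$. Requiring the coefficients of $X^{-1},\ldots,X^{-(M-1)}$ to vanish imposes $M-1$ equations on the $D$ unknowns $\beta_{j,l}$, with coefficients bounded by $H^M$. Since $D\ge2M$, Siegel's lemma gives a nonzero integer solution with $|\beta_{j,l}|\le DH^M$. By uniqueness of partial fractions, $R\ne0$. Its denominator divides a polynomial of degree $D$, so its order of vanishing at infinity is $M+\nu$ with $0\le\nu\le D-M$.

Put $G(X)=X^\nu R(X)$. This function vanishes at infinity to order exactly $M\ge1$, so it is the sum of its principal parts at the points $-h_j$. In the expansion
\[
 X^\nu=\sum_{i=0}^\nu\binom\nu i(-h_j)^{\nu-i}(X+h_j)^i
\]
the absolute values of the coefficients sum to at most $H^\nu$. Thus $G$ has the form \eqref{eq:G} with integers $c_{j,l}$, and
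\[
 \sum_{j,l}|c_{j,l}|\le H^\nu\sum_{j,l}|\beta_{j,l}|\le D^2H^D.
\]
The assertions about $g_s$ follow from \eqref{eq:laurent}.
\end{proof}

\section{High powers dividing a term}\label{sec:powers}

In the next statement the permitted interval length depends on $w$, which bounds the ratio $\log n/\log(x^b)$. It does \emph{not} depend on the exponent $b$.

\begin{proposition}[Spacing of high powers]\label{prop:powers}
Let $b\ge3$ and $H\ge8$ be integers, let $w\ge1$ be real, and let $x$ be an integer with
\begin{equation}\label{eq:hypotheses}
 x\ge k,\qquad x\ge H^{60w},\qquad n\le x^{wb}.
\end{equation}
Then there are at most $10w$ integers $q\in[x,x+H)$ such that $q^b$ divides one of $n+1,\ldots,n+k$.
\end{proposition}
\begin{proof}
Suppose there are more than $10w$ such integers. We construct a rational number $\Delta$ for which $n\Delta$ is very close to an integer, and then show that its size makes this impossible.

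\emph{Parameters.} Put
\[
 d=\lfloor b/3\rfloor,\qquad T=d-1,\qquad a=b-2d+1,\qquad B=H^{10wb}.
\]
Then $a+T+d=b$, $d\ge b/5$ and $b/3\le a-1\le b-2$. By \eqref{eq:hypotheses} we have $B\le x^{b/6}$, and therefore
\begin{equation}\label{eq:room}
 x^d\ge B,\qquad x^{(a-1)/2}\ge B.
\end{equation}
Some term is at least $x^b$, so $n\ge x^b-x\ge x^{b-1}\ge x^{(a+1)/2}$. Hence the integer $M$ defined by
\begin{equation}\label{eq:M}
 x^{(a-1)/2}\le nx^{-M}<x^{(a+1)/2}
\end{equation}
satisfies $1\le M\le wb$.

Let $r=\lceil2M/d\rceil$. Since $r\le\lceil10w\rceil$, we can choose distinct integers $q_j=x+h_j$, $1\le j\le r$, with $0\le h_j<H$ and each $q_j^b$ dividing a term. The number $D=rd$ satisfies $2M\le D\le3wb$. As $D^2\le H^D$, the function $G$ given by Lemma~\ref{lem:auxiliary} has
\begin{equation}\label{eq:height}
 \sum_{j,l}|c_{j,l}|\le A,\qquad|g_s|\le AH^s,\qquad A:=H^{6wb}.
\end{equation}
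Define
\begin{equation}\label{eq:Delta}
 \Delta=\sum_{t=0}^T\binom{M+T+a}{T-t}\frac{x^t}{a!\,t!}\,G^{(a+t)}(x).
\end{equation}
We evaluate $\Delta$ from each of the two expressions in \eqref{eq:G}, using
\begin{equation}\label{eq:differentiate}
 \frac1{a!\,t!}\frac{\mathrm d^{a+t}}{\mathrm dX^{a+t}}(X+h)^{-l}
 =\binom{-l}a\binom{-l-a}t(X+h)^{-l-a-t}.
\end{equation}
The numerical estimates below use $2\le H^{1/3}$, $M\le wb$ and $d\le b/3\le wb/3$.

\emph{Distance to the integers.} The partial fraction expansion gives
\[
 n\Delta=\sum_{j=1}^r\sum_{l=1}^d\sum_{t=0}^T
 c_{j,l}\binom{M+T+a}{T-t}\binom{-l}a\binom{-l-a}t\,x^t\,\frac n{q_j^{\,l+a+t}}.
\]
Since $l+a+t\le b$, the denominator $q_j^{\,l+a+t}$ divides a term. As $k\le x\le q_j$ and $l\ge1$, it follows that
\[
 \left\|\frac n{q_j^{\,l+a+t}}\right\|\le\frac k{q_j^{\,l+a+t}}\le x^{-a-t}.
\]
All the other factors are integers. The last two binomial coefficients have absolute value at most $2^b$ each, and the first has sum over $t$ at most $2^{M+b}$. Hence
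\begin{equation}\label{eq:near-integer}
 \|n\Delta\|\le2^{M+3b}Ax^{-a}\le H^{8wb}x^{-a}.
\end{equation}

\emph{Size.} Now differentiate the Laurent series term by term. Vandermonde's identity
\[
 \sum_{t=0}^T\binom{M+T+a}{T-t}\binom{-s-a}t=\binom{M+T-s}T
\]
and \eqref{eq:differentiate} give
\begin{equation}\label{eq:series}
 \Delta=\sum_{s\ge M}g_s\binom{-s}a\binom{M+T-s}Tx^{-s-a}.
\end{equation}
The last binomial coefficient equals $1$ at $s=M$ and vanishes for $M<s\le M+T$. This gap is the purpose of \eqref{eq:Delta}: without it the terms just after the first could cancel it. For $s\ge M+T+1=M+d$, the same coefficient has absolute value $\binom{s-M-1}T\le2^s$. Also $|\binom{-s}a|\le2^{s+b}$. Thus
\[
 x^{M+a}\Delta=g_M\binom{-M}a+\theta,
\]
where, by \eqref{eq:height}, \eqref{eq:room} and $x\ge8H$,
\begin{align*}
 |\theta|&\le2^bAx^M\sum_{s\ge M+d}\left(\frac{4H}x\right)^s
 \le2^{b+1}A(4H)^{M+d}x^{-d}\\
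 &\le H^{9wb}x^{-d}\le\frac12.
\end{align*}
The leading term $g_M\binom{-M}a$ is a nonzero integer of absolute value at most $2^{M+b}AH^M\le H^{8wb}$. Consequently
\[
 \frac12\le x^{M+a}|\Delta|\le\frac B2.
\]
Multiplying by $nx^{-M-a}$ and using \eqref{eq:M} and \eqref{eq:room}, we obtain
\begin{equation}\label{eq:window}
 \frac B2\,x^{-a}\le|n\Delta|<\frac B2\,x^{-(a-1)/2}\le\frac12.
\end{equation}
Therefore $\|n\Delta\|=|n\Delta|\ge\frac12H^{10wb}x^{-a}$, which contradicts \eqref{eq:near-integer}.
\end{proof}

\section{Completion of the main theorems}\label{sec:completion}

The two propositions are combined through the following inequality. It rests on Erd\H os's device of discarding one term for each prime \cite{Er55}.

\begin{lemma}[Mass inequality]\label{lem:mass}
Let $y\ge k$, let $b\ge2$ be an integer, and let $\mathcal E$ be the set of primes $p\in(k,y]$ such that $p^b$ divides a term. Then
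\begin{equation}\label{eq:mass-inequality}
 S(n,k;y)\le\frac ku+\pi(k)+|\mathcal E|+\frac{(b-1)\Theta(y)}{\log n}.
\end{equation}
\end{lemma}
\begin{proof}
For each prime $p\le k$, discard a term $n+i_p$ on which the valuation $v_p$ is largest. For each $p\in\mathcal E$, discard the unique term divisible by $p$. Let $\Pi$ be the product of those remaining terms that have no prime factor exceeding $y$. Then
\[
 \log\Pi\ge\bigl(S(n,k;y)-\pi(k)-|\mathcal E|\bigr)\log n.
\]
If $p\le k$ and $i\ne i_p$, then $v_p(n+i)\le v_p(i-i_p)$. Hence
\[
 v_p(\Pi)\le v_p\bigl((i_p-1)!\,(k-i_p)!\bigr)\le v_p(k!).
\]
Every other prime factor $p$ of $\Pi$ lies in $\mathcal P(y)\setminus\mathcal E$ and divides just one term, so $v_p(\Pi)\le b-1$. Thus $\log\Pi\le k\log k+(b-1)\Theta(y)$. Comparing the two bounds proves the lemma.
\end{proof}

Let $k$ be large, $n\ge k^{3/2}$ and $k\le y\le kL^2$. Choose
\begin{equation}\label{eq:choice}
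 H=\lceil L^4\rceil,\qquad
 w=\frac L{60\log H}=(1+o(1))\frac L{240L_2},\qquad
 b=\max\{3,\lceil u/w\rceil\}.
\end{equation}
Then $H^{60w}=k$ and $n\le k^{wb}$, so \eqref{eq:hypotheses} holds for every integer $x\ge k$. Covering $(k,y]$ by intervals of length $H$, we find from Proposition~\ref{prop:powers} that
\[
 |\mathcal E|\le10w\left(\frac yH+1\right)\ll\frac kL.
\]
Also $\pi(k)\ll k/L$.

Put $u_1=c_1(L/L_2)^{1/2}$, which is less than $3w$ for large $k$. If $u\le3w$ then $b=3$, while if $u>3w$ then $b-1<u/w$. In \eqref{eq:mass-inequality}, use Proposition~\ref{prop:primes} when $u\le u_1$, and $\Theta(y)\le(1+o(1))y$ otherwise. This gives
\begin{equation}\label{eq:three-ranges}
 S(n,k;y)\le\frac ku+O\left(\frac{kL_2}L\right)+
 \begin{cases}
 0,&u\le u_1,\\
 (2+o(1))\,y/(uL),&u_1<u\le3w,\\
 (1+o(1))\,y/(wL),&u>3w.
 \end{cases}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
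In each range the last term of \eqref{eq:three-ranges} is $O(y/(u_1L))$, which proves \eqref{eq:count}. Take $y=ckL^{3/2}L_2^{-1/2}$ with $c>0$ a sufficiently small absolute constant. Since $1/u\le2/3$, the bound \eqref{eq:count} gives $S(n,k;y)<k$ for large $k$. This is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:position}]
We may assume $P(n,k)\le kL^2$. Take $y=\max\{k,P(n,k)\}$, so that $S(n,k;y)=k$. By \eqref{eq:three-ranges}, the range $u\le u_1$ cannot occur. In the other two ranges $1/u=o(1)$, and \eqref{eq:three-ranges} gives, respectively,
\[
 y\ge\Bigl(\frac12-o(1)\Bigr)k\log n,\qquad
 y\ge(1-o(1))\,kwL=\Bigl(\frac1{240}-o(1)\Bigr)\frac{kL^2}{L_2}.
\]
Both lower bounds exceed $k$, so $y=P(n,k)$, and \eqref{eq:position} follows.
\end{proof}

\section{Runs of smooth numbers and binomial coefficients}\label{sec:application}

For $n<k^{3/2}$ we use a consequence of Ingham's theorem \cite{In}: the interval $(n,n+n^{2/3}]$ contains a prime for every sufficiently large $n$. In particular, a block with $n$ large and $n<k^{3/2}$ has a prime term.

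\begin{proof}[Proof of Corollary~\ref{cor:runs}]
With $c$ as in Theorem~\ref{thm:main}, put
\[
 k=\left\lceil\frac2c\,y\,\frac{(\log\log y)^{1/2}}{(\log y)^{3/2}}\right\rceil.
\]
For large $y$ the right side of \eqref{eq:main} exceeds $y$. Consider a block of $k$ terms, all greater than $y$. If $n\ge k^{3/2}$, Theorem~\ref{thm:main} gives a prime factor greater than $y$. Otherwise one of the terms is itself prime. Hence $f(y)\le k$.
\end{proof}

\begin{corollary}\label{cor:binomial}
For all sufficiently large $k$ and all $m\ge2k$, the coefficient $\binom mk$ has a prime factor at least
\[
 \min\left\{m-k+1,\ c\,k\,\frac{(\log k)^{3/2}}{(\log\log k)^{1/2}}\right\}.
\]
\end{corollary}
\begin{proof}
Take $n=m-k\ge k$. Apply Theorem~\ref{thm:main} if $n\ge k^{3/2}$, and choose a prime term otherwise. In either case the prime exceeds $k$, so it survives division of $(n+1)\cdots(n+k)$ by $k!$.
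\end{proof}

\section*{Scope of the results}
These theorems fall short of the conjectures recorded in \cite{Bl}, namely that the second entry in Corollary~\ref{cor:binomial} can be replaced by $k^{1+\delta}$ for some $\delta>0$, and that $f(y)$ is bounded by a power of $\log y$. The exponent $3/2$ comes from the range of Vinogradov's estimate. If \eqref{eq:prime-bound} were known for $3/2\le u\le U$, with $U\le L/L_2$, the same proof would give $P(n,k)\gg kLU$. We have not computed the constant $c$ or the threshold for $k$.

\end{document}
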